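# Universality of the whole spectrum of a Wigner matrix in total variation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the joint law of all $N$ eigenvalues of a real or complex Wigner matrix up to an error $N^{-c}$ in total variation. It is the GOE or GUE eigenvalue law multiplied by an explicit function of $\operatorname{Tr}H$, $\operatorname{Tr}H^2$ and $\operatorname{Tr}H^4$. The entry laws need only have all moments and dominate a multiple of Lebesgue measure on some interval. No smoothness, moment matching or Gaussian component is assumed. It follows that the Wigner and Gaussian spectra are mutually contiguous. They can also be coupled so that, with probability tending to one, the first is exactly the image of the second under an explicit cubic polynomial.

## 1. Introduction

### 1.1 Previous results

The classical universality theorems for Wigner matrices [ESY, TV, BEYY] concern boundedly many eigenvalues at a time. Landon and Sosoe [LS1], and Bourgade and Mody [BM], proved Gaussian fluctuations of a single bulk eigenvalue. Landon and Sosoe also showed that the fourth cumulant shifts its mean by a cubic polynomial of size $1/N$, as Tao and Vu had conjectured.

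Statistics that depend finely on all the eigenvalues have been treated one at a time.

* Bourgade [B] proved universality of the smallest gap for smooth entries. Zhang [Z] removed smoothness in the complex case and stated the real case as a conjecture.
* Bourgade, Lopatto and Zeitouni [BLZ] found the maximum of the log-characteristic polynomial to leading order. Augeri and Zeitouni [AZ] found the second order for Gaussian ensembles. By [BLZ] it extends to Gaussian-divisible entries, and [AZ] remark that the methods of [Z] seem to go further.
* Landon and Sosoe [LS2] proved the central limit theorem for bulk test functions in $H^{1/2+\varepsilon}$, for smooth entries. The endpoint regularity, conjectured by Johansson [J], is known for the GUE [K].

These results raise the question of whether the entire spectrum is universal. For invariant ensembles, transport maps answer it using the explicit density [BFG]. The closest result without such a density is due to Chen and Li [CL]. They assume that polynomials of degree $C\log N$ cannot distinguish a random matrix from the GOE, and add a fixed amount of GOE noise. They show that the spectrum is then close to the GOE spectrum in total variation. Their theorem requires the noise, and it does not apply when the fourth cumulant is nonzero.

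### 1.2 New results

Let $\mathbb S$ be the space of $N\times N$ real symmetric ($\beta=1$) or Hermitian ($\beta=2$) matrices, with
$$\langle A,B\rangle=\tfrac{\beta N}{2}\operatorname{Tr}AB,\qquad |A|^2=\langle A,A\rangle,\qquad r=|I|=N\sqrt{\beta/2}.$$
We use an orthonormal basis $(b_e)$. Its diagonal elements are $\sqrt{2/(\beta N)}\,E_{ii}$. Its off-diagonal elements are $(\zeta E_{ij}+\bar\zeta E_{ji})/\sqrt{\beta N}$ for $i<j$, where $\zeta=1$ if $\beta=1$ and $\zeta\in\{1,\mathrm i\}$ if $\beta=2$.

A *Wigner matrix* is $H=\sum_e x_eb_e$ with independent centered coordinates having all moments. The off-diagonal coordinates have law $\mu$, with variance $1$ and fourth cumulant $\kappa$. The diagonal ones have law $\nu$, with variance $v$. Standard Gaussian coordinates give the GOE or GUE, denoted $G$. We write $\lambda(A)$ for the ordered spectrum of $A$.

A law is *Doeblin* if it dominates a positive multiple of Lebesgue measure on some interval. Uniform and exponential laws are Doeblin, as is any mixture giving one of them positive weight.

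Let $C_k$ and $U_k$ be the monic Chebyshev polynomials on $[-2,2]$, so that $C_k(2\cos\theta)=2\cos k\theta$ and $C_k'=kU_{k-1}$. Define $Y=(Y_1,Y_2,Y_4)$ by
$$Y_k(A)=\tfrac1k\sqrt{\beta/2}\,\big(\operatorname{Tr}C_k(A)-\mathbb E\operatorname{Tr}C_k(G)\big).$$
Let $Z=(Z_1,Z_2,Z_4)$ have independent components
$$Z_1\sim\mathcal N(0,v),\qquad Z_2\sim\mathcal N\Big(\frac{v-1}{\sqrt{2\beta}},\frac{2+\kappa}4\Big),\qquad Z_4\sim\mathcal N\Big(\frac{\kappa}{4\sqrt{2\beta}},\frac14\Big).$$
Let $p$ be its density, let $p_0$ be the density for $v=1$, $\kappa=0$, and put $L=p/p_0$.

**Theorem 1.** Let $\mu,\nu$ be Doeblin. There are $a,c>0$ such that, for large $N$ and every Borel set $\mathcal E\subset\mathbb R^N$,
$$\Big|\mathbb P(\lambda(H)\in\mathcal E)-\mathbb E\Big[\mathbf 1_{\lambda(G)\in\mathcal E}\;L(Y(G))\,\mathbf 1_{|Y(G)|^2\le a\log N}\Big]\Big|\le N^{-c}.$$
The laws of $\lambda(H)$ and $\lambda(G)$ are mutually contiguous. Their total variation distance tends to $\frac12\int|p-p_0|$, which is zero exactly when $\kappa=0$ and $v=1$.

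So every statement about eigenvalues that holds for $G$ with probability $1-o(1)$ also holds for $H$ with probability $1-o(1)$.

**Theorem 2 (exact coupling).** Let $\mu,\nu$ be Doeblin. Take $Z$ independent of $G$, and set
$$Q(x)=x+\frac{Z_1-Y_1(G)}r+\frac{Z_2-Y_2(G)}r\,x+\frac{\kappa}{4\beta N}(x^3-2x).$$
There is a coupling of $H$ and $(G,Z)$ such that
$$\mathbb P\big(\lambda_i(H)=Q(\lambda_i(G))\text{ for all }1\le i\le N\big)\to1 .$$

The cubic term is the one found in the mean of a single eigenvalue in [LS1, Theorem 1.4]. Here it appears in an exact identity for all eigenvalues at once.

**Theorem 3 (moment matching).** Let $H,\tilde H$ be Wigner matrices with Doeblin laws whose first $k$ moments agree, on and off the diagonal. Then
$$d_{\rm TV}(\lambda(H),\lambda(\tilde H))\le CN^{2-k/1200}.$$

Three applications follow in a few lines each.

**Corollary 4.** Let $\mu,\nu$ be Doeblin.

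1. If $\beta=1$, then $\mathbb P\big(N^{3/2}\min_i(\lambda_{i+1}-\lambda_i)>x\big)\to e^{-x^2/16}$ for $x\ge0$.
2. For $0<\eta<1$,
$$\max_{\eta\le|E|\le2-\eta}\Big(\log|\det(E-H)|-N\big(\tfrac{E^2}4-\tfrac12\big)\Big)=\sqrt{\tfrac2\beta}\Big(\log N-\big(\tfrac34+o_{\mathbb P}(1)\big)\log\log N\Big).$$
3. If $\beta=2$ and $\varphi\in H^{1/2}(\mathbb R)$ has compact support in $(-2,2)$, then $\operatorname{Tr}\varphi(H)-\mathbb E\operatorname{Tr}\varphi(G)$ converges in law to a Gaussian.

Some hypothesis on the laws is needed in Theorem 1, since discrete entries give a discrete spectral law. We make no claim about discrete entries, and the exponents are not optimized.

### 1.3 Method

The main random matrix input is the local semicircle law. We do not use Dyson Brownian motion.

The gradient of a spectral function commutes with $H$. A derivative in one entry is therefore unchanged when its direction is averaged under conjugation by $e^{\mathrm isH}$, and the averaged direction has small norm. In Section 3 we move this direction onto the few entries that carry continuous noise, and integrate by parts there. This proves Theorem 3 and reduces Theorem 1 to smooth test functions.

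In Section 4 we show that, on spectral functions, the terms of the cumulant expansion reduce to derivatives along three explicit vector fields. Section 5 solves the resulting equations.

Several tools come from elsewhere. Entry swapping is used as in [TV], and cumulant expansions as in [LP, LS1]. Splitting a Doeblin law in order to integrate by parts follows [BC]. The inversion of a sampling operator is modeled on matrix completion [CR]. The rotations of Section 4 are those behind the eigenvector moment flow [BY]. Matching many moments by a Gaussian-divisible law also appears in [Z].

## 2. Preliminaries

Throughout, $N$ is large. Constants may depend on the entry laws and on fixed indices.

We write $\|\cdot\|$ for operator norms, and $\|A\|_1,\|A\|_2$ for the Schatten norms of a matrix. Tensors and linear maps on $(\mathbb S,|\cdot|)$ have Hilbert–Schmidt norm $\|\cdot\|_{\rm HS}$, and $\operatorname{tr}$ is the trace of a map on $\mathbb S$. The derivative along $b_e$ is $\partial_e$.

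A function on $\mathbb S$ is *invariant* if it depends only on the spectrum. A vector field $S$ is *equivariant* if it commutes with orthogonal ($\beta=1$) or unitary ($\beta=2$) conjugation. Then $S(A)$ is diagonal in every eigenbasis of $A$, because it is fixed by sign changes of the eigenvectors. Gradients of invariant functions are equivariant.

An event has *overwhelming probability* if its complement has probability $O(N^{-D})$ for every $D$. We write $\xi\prec\zeta$ if $|\xi|\le N^\varepsilon\zeta$ with overwhelming probability for each $\varepsilon>0$. The quantities to which we apply this have $L^q$ norms bounded by powers of $N$, so these bounds are equivalent to bounds on all moments.

We have
$$\|A\|\le\|A\|_2\le\sqrt{2/N}\,|A|,\qquad \sum_eb_eXb_e=\tfrac1N\big((\operatorname{Tr}X)I+(\tfrac2\beta-1)X^{\mathsf T}\big).\tag{2.1}$$
If $\mathsf L$ is a $j$-linear map from $\mathbb S^j$ to a Hilbert space, then
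$$|\mathsf L[B_1,\dots,B_j]|\le M\textstyle\prod_i\|B_i\|\ \text{ for all }B_i\quad\Longrightarrow\quad\|\mathsf L\|_{\rm HS}\le C_jM.\tag{2.2}$$
Indeed, $\|\mathsf L\|_{\rm HS}^2=\mathbb E|\mathsf L[G_1,\dots,G_j]|^2$ for independent copies of $G$, and $\mathbb E\|G\|^2\le C$. Viewing a form as taking values in the linear functionals of $B_1$, we deduce
$$\big\|(B_1,\dots,B_j)\mapsto\operatorname{Tr}(XB_1M_1\cdots B_jM_j)\big\|_{\rm HS}\le C_jN^{-1/2}\|X\|_2\textstyle\prod_i\|M_i\|.\tag{2.3}$$

Let $\rho$ be the semicircle law and $\varepsilon_0=10^{-4}$. Call $H\in\mathbb S$ *regular* if:

* $\|H\|\le2+N^{-1/3}$;
* every unit eigenvector $u$ satisfies $\max_i|u(i)|^2\le N^{\varepsilon_0-1}$;
* $|\mathbf 1_I(H)_{ij}-\mathbf 1_{i=j}\,\rho(I)|\le N^{-1/3}$ for all $i,j$ and all intervals $I$.

For regular $H$, integration by parts gives
$$\Big|\varphi(H)_{ij}-\mathbf 1_{i=j}\int\varphi\,d\rho\Big|\le CN^{-1/3}\|\varphi'\|_{L^1[-3,3]}.\tag{2.4}$$

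**Lemma 2.1.** Let $H$ have independent centered coordinates with uniformly bounded moments, of variance $1$ off the diagonal and $v$ on it. With overwhelming probability $H$ is regular, and so is every matrix obtained by replacing one coordinate by a number in $[-N^{1/10},N^{1/10}]$.

*Proof.* Let $m$ be the Stieltjes transform of $\rho$. The local semicircle law and rigidity [EYY, EKYY, BK] state that, with overwhelming probability, $\|H\|\le2+N^{\varepsilon-2/3}$ and
$$\max_{i,j}\big|(H-z)^{-1}_{ij}-\mathbf 1_{i=j}\,m(z)\big|\le N^\varepsilon(N\operatorname{Im}z)^{-1/2}$$
for $|\operatorname{Re}z|\le10$ and $N^{2\varepsilon-1}\le\operatorname{Im}z\le10$. The replacement changes $H$ by $O(N^{-2/5})$ in at most two entries. By the resolvent identity it changes these resolvent entries by $O(N^{-2/5})$.

The eigenvector bound follows from $|u(i)|^2\le\eta\operatorname{Im}(H-\lambda-\mathrm i\eta)^{-1}_{ii}$. The standard Helffer–Sjöstrand argument [BK] gives the bound on spectral projections, with error $O(N^{\varepsilon-2/5})$. ∎

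## 3. Moment matching in total variation

Let $H$ be a hybrid of the two matrices in Theorem 3: its coordinates are independent, and each has one of the two corresponding laws. Fix a coordinate $e$, and let $H^w$ be $H$ with $x_e$ replaced by the number $w$.

**Proposition 3.1.** Let $F$ be smooth and invariant, with bounded derivatives and $|F|\le1$. There is a smooth function $\psi$ such that, for $|w|\le N^{1/10}$ and all $D,k,\varepsilon$,
$$|\mathbb EF(H^w)-\psi(w)|\le C_DN^{-D},\qquad|\psi^{(k)}(w)|\le C_{k,\varepsilon}N^{\varepsilon-k/1200}.$$
The constants do not depend on $F$, on $e$ or on the hybrid.

*Proof of Theorem 3.* Such functions $F$ determine the total variation distance. Indeed, continuous compactly supported invariant functions do, and these can be smoothed by a small Gaussian convolution.

Swap the coordinates one at a time. In each swap, restrict to $|x_e|\le N^{1/10}$ and expand $\psi$ to order $k$ at $0$. The truncated moments agree up to $O(N^{-D})$, and the remainder is $O(N^{-k/1200})$. There are at most $N^2$ swaps. ∎

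The rest of this section proves the proposition.

### Step 1. Splitting the entries

Put $\sigma=1/\log N$.

**Lemma 3.2.** Given a Doeblin law $\mu$ with all moments, there are $K=K(N)\to\infty$, a random triple $(y,\iota,\delta)$ with $\iota\in\{0,1\}$, and an independent standard Gaussian $g$, such that $x=y+\iota\sigma g$ has the following properties.

1. Its moments are bounded uniformly in $N$, and its law is within $Ce^{-c\log^2N}$ of $\mu$ in total variation.
2. $|\delta|\le\log^2N$, and $\delta=1$ whenever $\iota=0$.
3. $\mathbb E[\delta^mx^j]=0$ for odd $m\le K$ and $0\le j\le K$.

*Proof.* Suppose $\mu\ge\alpha\,\mathrm{Leb}$ on a bounded interval $I$, with $\alpha\le1$. First fix $K$. Choose distinct points $c_0,\dots,c_K$ in the middle half of $I$. Let $\gamma_l=\mathcal N(c_l,\sigma^2)$ and $\pi_0=\alpha\sigma/(K+1)$. The measure $\mu-\pi_0\sum_l\gamma_l|_I$ is nonnegative; let $\mu'$ be its normalization.

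For each $l$, take $(y,\iota)=(c_l,1)$ with probability $\pi_0$. Otherwise take $y\sim\mu'$, $\iota=0$ and $\delta=1$. This gives property 1, uniformly in $K$.

The matrix $(\int x^jd\gamma_l)_{0\le j,l\le K}$ converges to a Vandermonde matrix. So there are numbers $\alpha_l$, with $|\alpha_l|\le C_K\log N$, such that
$$(1-\alpha\sigma)\int x^jd\mu'+\pi_0\sum_l\alpha_l\int x^jd\gamma_l=0\qquad(0\le j\le K).$$
For property 3 it suffices to choose $\delta$, in case $l$, with all odd moments up to order $K$ equal to $\alpha_l$.

For $A\ge1$, another Vandermonde system gives $\theta_1,\dots,\theta_K$ with $|\theta_j|\le C_K/A$ and $\sum_j\theta_j(jA)^m=1$ for $1\le m\le K$. Take $A=1+KC_K|\alpha_l|$. Let $\delta=\operatorname{sgn}(\alpha_l\theta_j)\,jA$ with probability $|\alpha_l\theta_j|$, and $\delta=0$ otherwise. This has the required moments, and $|\delta|\le C_K'\log N$. Finally let $K\to\infty$ slowly enough that $C_K'\le\log N$. ∎

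Apply the lemma independently to each coordinate $f\ne e$. The change of law is negligible, and $H^w$ remains regular with overwhelming probability. From now on we write $H$ for $H^w$.

Set $\iota_e=0$ and $\delta_e=1$, and define an operator on $\mathbb S$ by $\Delta b_f=\delta_fb_f$. Call $f$ *active* if $\iota_f=1$. The range of $I-\Delta$ is supported on the active coordinates.

### Step 2. Time averaging

Define
$$\mathcal A_TB=\frac1{2T}\int_{-T}^Te^{\mathrm isH}Be^{-\mathrm isH}\,ds.$$
This is a self-adjoint contraction of $\mathbb S$, and it fixes $\nabla F(H)$. By Duhamel's formula, its derivatives in $H$ satisfy
$$\|D^m\mathcal A_T[B_1,\dots,B_m]\|\le(2T)^m\textstyle\prod_i\|B_i\|.\tag{3.1}$$
Put
$$T=N^{1/100},\quad T_0=N^{1/300},\quad\mathcal B=\mathcal A_{T_0},\quad\bar b=\mathcal A_Tb_e,\quad J=D\bar b:\mathbb S\to\mathbb S.$$

**Lemma 3.3.** If $H$ is regular, then for all $f$,
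$$|\mathcal Bb_f|^2\le\frac C{T_0},\quad|\bar b|^2\le\frac CT,\quad\|J\|\le\frac{CT}{\sqrt N},\quad\|J\|_{\rm HS}\le C,\quad\sum_{f'}J_{f'f'}^2\le\frac CT,\quad|\operatorname{tr}J^2|\le\frac CT.$$

*Proof.* Let $\omega(s)=(1+|s|)^{-3/2}$. The Fourier transform of $\rho$ is $O(\omega)$. By (2.4), for $|s|\le4T$ all entries of $e^{\mathrm isH}$ are $O(\omega(s))$, and the off-diagonal ones are $O(TN^{-1/3})$. Hence
$$|\operatorname{Tr}e^{\mathrm isH}|\le CN\omega(s),\qquad|\operatorname{Tr}(b_fe^{\mathrm isH}b_fe^{\mathrm is'H})|\le CN^{-1}\omega(s)\omega(s').\tag{3.2}$$
This gives the first two bounds. The third follows from (3.1) and (2.1).

Let $R_{s,u}=e^{\mathrm i(s-u)H}b_ee^{-\mathrm isH}$, so that $\|R_{s,u}\|_1\le2N^{-1/2}$. Then $J=J_1+J_2$, where
$$J_1B=\frac{\mathrm i}{2T}\int_{-T}^T\!\int_0^se^{\mathrm iuH}BR_{s,u}\,du\,ds,\qquad J_2B=(J_1B^*)^*.$$
Both are complex-linear maps on $M_N(\mathbb C)$. On that space $B\mapsto XBX'$ has trace $\operatorname{Tr}X\operatorname{Tr}X'$, and $B\mapsto XB^{\mathsf T}X'$ has trace $\operatorname{Tr}(XX'^{\mathsf T})$. Thus (3.2) gives
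$$\|J\|_{\rm HS}^2\le CT^{-2}\int_{[-T,T]^4}\omega(u-u')\,\omega(s-s')\le C.$$

*The diagonal of $J$.* Let $e$ sit at position $(i,j)$ and $f$ at $(p,q)$, and write $R=R_{s,u}$. The integrand of $J_{ff}$ is at most $C(|R_{pp}|+|R_{qq}|+|R_{pq}|+|R_{qp}|)$. For $p\in\{i,j\}$ we have $\sqrt N|R_{pp}|\le C\omega(s-u)\omega(s)$. For other $p$,
$$\sqrt N|R_{pp}|\le CTN^{-1/3}\big(|(e^{\mathrm i(s-u)H})_{pi}|+|(e^{\mathrm i(s-u)H})_{pj}|\big).$$
So the $\ell^2$ norm in $f$ of the integrand is at most $C\omega(s-u)\omega(s)+CTN^{-1/3}$. Integrating gives $(\sum_fJ_{ff}^2)^{1/2}\le C/T$.

*The trace of $J^2$.* For $\beta=2$, $\operatorname{tr}J^2$ equals the trace on $M_N(\mathbb C)$. For $\beta=1$ it is the average of that trace and the trace of $J^2$ composed with transposition. The mixed terms $J_1J_2$, $J_2J_1$ and all transposed terms have integrands $O(1/N)$, by the bound on $\|R_{s,u}\|_1$. They contribute $O(T^2/N)$.

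The traces of $J_1^2$ and $J_2^2$ are complex conjugates. By (3.2) they are at most
$$CT^{-2}\int\omega(\alpha)\,\omega(\gamma)\,\omega(\alpha+\gamma)\,ds\,du\,ds'\,du',\qquad\alpha=u+u',\quad\gamma=s'-u'-s,$$
where $u$ lies between $0$ and $s$, and $u'$ between $0$ and $s'$. If $s,s'$ have the same sign, then $|u|\le|\alpha|$. Otherwise $|u|\le|s|\le|\gamma|$. Changing variables to $(s,u,\alpha,\gamma)$ bounds the expression by
$$CT^{-1}\iint(|\alpha|+|\gamma|)\,\omega(\alpha)\omega(\gamma)\omega(\alpha+\gamma)\,d\alpha\,d\gamma\le C/T,$$
because $\omega*\omega\le C\omega$. ∎

### Step 3. The weights act as random signs

**Lemma 3.4.** We have
$$\|\mathcal B\Delta\mathcal B\|\prec T_0^{-1/2},\qquad\|\mathcal B\Delta J\|_{\rm HS}\prec T_0^{-1/2},\qquad\operatorname{tr}\big[((I-\Delta)J)^2\big]\prec T^{-1}.$$

*Proof.* Fix an integer $q$. Each of
$$\operatorname{tr}[(\mathcal B\Delta\mathcal B)^{2q}],\qquad\|\mathcal B\Delta J\|_{\rm HS}^{2q},\qquad\big(\operatorname{tr}[((I-\Delta)J)^2]\big)^{2q}$$
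is a nonnegative polynomial of degree at most $4q$ in the $\delta_f$. Its coefficients are functions of $x$. By (3.1), their $m$-th derivatives in any coordinate are at most $C_{q,m}N^{C_q}(T/\sqrt N)^m$.

Suppose a monomial contains some $\delta_f$, $f\neq e$, to an odd power. Expand its coefficient in $x_f$ to a high fixed order. The Taylor polynomial contributes zero expectation, by Lemma 3.2(3) and independence. So this term has expectation $O(N^{-D})$ for every $D$.

We may therefore replace each $\delta_f$, $f\ne e$, by $\epsilon_f\delta_f$, where the $\epsilon_f$ are uniform signs independent of everything else. For an upper bound we may also insert a sign at $e$, at the cost of a factor $2$. As $q$ is arbitrary, it suffices to prove the lemma with these signs, conditionally on $(x,\delta)$ and for regular $H$.

Put $v_f=\mathcal Bb_f$, so that $\sum_fv_f\otimes v_f=\mathcal B^2\le I$. For symmetric $d\times d$ matrices $M_f$, the matrix Khintchine inequality [Tr] states that
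$$\mathbb P\Big(\big\|\textstyle\sum_f\epsilon_fM_f\big\|>t\Big)\le2d\exp\Big(-t^2\big/\big(2\|\textstyle\sum_fM_f^2\|\big)\Big).$$
It gives $\|\sum_f\epsilon_f\delta_f\,v_f\otimes v_f\|\prec\max_f|v_f|$, which is the first bound. Khintchine's inequality in Hilbert space gives
$$\Big\|\sum_f\epsilon_f\delta_f\,v_f\otimes J^*b_f\Big\|_{\rm HS}\prec\max_f|v_f|\,\|J\|_{\rm HS},$$
which is the second. The third quantity equals
$$\operatorname{tr}J^2+\sum_f\delta_f^2J_{ff}^2-2\sum_f\epsilon_f\delta_f(J^2)_{ff}+\sum_{f\ne f'}\epsilon_f\epsilon_{f'}\delta_f\delta_{f'}J_{ff'}J_{f'f}.$$
The first two terms are $\prec T^{-1}$ by Lemma 3.3. By hypercontractivity the last two are $\prec\|J\|\|J\|_{\rm HS}\le CTN^{-1/2}$. ∎

### Step 4. A vector field on the active coordinates

Where $\|\mathcal B\Delta\mathcal B\|\le1/2$, define
$$\hat b=(I-\mathcal B\Delta\mathcal B)^{-1}\mathcal B\Delta\bar b,\qquad W=(I-\Delta)(\bar b+\mathcal B\hat b).$$
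The field $W$ is supported on the active coordinates. We have $\hat b=\mathcal B\Delta(\bar b+\mathcal B\hat b)$, and both $\mathcal B$ and $\mathcal A_T$ fix $\nabla F$. Therefore
$$\langle\nabla F,W\rangle=\langle\nabla F,\ \bar b+\hat b-\mathcal B\Delta(\bar b+\mathcal B\hat b)\rangle=\langle\nabla F,\bar b\rangle=\partial_eF.\tag{3.3}$$

To define $W$ everywhere, let $\vartheta=\operatorname{tr}[(2\mathcal B\Delta\mathcal B)^{2400}]$. Lemma 3.4 gives $\vartheta\prec N^{-2}$. Take a smooth cutoff $h$ equal to $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. Replace $W$ by $h(\vartheta)W$, and put $\chi=h(2\vartheta)$. Then (3.3) holds on the support of $\chi$. All derivatives of $W$ and $\chi$ are bounded by powers of $N$. With overwhelming probability both cutoffs equal $1$ near $H$.

Write $W=\mathcal T\bar b$, with $\mathcal T=(I-\Delta)\big(I+\mathcal B(I-\mathcal B\Delta\mathcal B)^{-1}\mathcal B\Delta\big)$. Then $|W|\prec T^{-1/2}$, and
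$$DW=(I-\Delta)J+(I-\Delta)\mathcal B(I-\mathcal B\Delta\mathcal B)^{-1}\mathcal B\Delta J+(D\mathcal T[\,\cdot\,])\bar b.$$
The second term has Hilbert–Schmidt norm $\prec T_0^{-1/2}$ by Lemma 3.4. By (3.1) and (2.2), the third has Hilbert–Schmidt norm $\prec T_0|\bar b|\prec T_0^{-1/2}$. Lemmas 3.3 and 3.4 now give
$$\sigma^{-2}|W|^2+\operatorname{tr}[(DW)^2]\prec N^{-1/600}.\tag{3.4}$$
From (3.1) we also have the cruder bounds
$$|D^mW[B_1,\dots,B_m]|\prec T^m\textstyle\prod_i\|B_i\|\qquad(m\ge0),\tag{3.5}$$
simultaneously for all $B_i$.

### Step 5. Integration by parts

Condition on all the triples $(y_f,\iota_f,\delta_f)$. The active coordinates are then independent Gaussians. For a field $S$ supported on them, let
$$\mathfrak d(S)=\sum_{f\text{ active}}\big(\sigma^{-2}(x_f-y_f)S_f-\partial_fS_f\big),$$
so that $\mathbb E\,D\Theta[S]=\mathbb E[\Theta\,\mathfrak d(S)]$. Meyer's inequality [N, §1.5] gives the dimension-free bound
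$$\|\mathfrak d(S)\|_{L^q}\le C_q\,\big\|\,\sigma^{-1}|S|+\|DS\|_{\rm HS}\big\|_{L^q}\qquad(1<q<\infty).\tag{3.6}$$
Direct differentiation along any field $S'$ gives
$$D(\mathfrak dS)[S']=\mathfrak d(DS[S'])+\sigma^{-2}\langle S,S'\rangle+\operatorname{tr}(DS\,DS').\tag{3.7}$$

Let $\mathcal D$ be differentiation along $b_e-W$. If $\Theta$ is supported in the support of $\chi$, then (3.3) gives
$$\frac d{dw}\mathbb E[F\Theta]=\mathbb E\big[F\,(\mathcal D+\mathfrak dW)\Theta\big].$$
Take $\psi(w)=\mathbb E[F\chi]$. The first claim of Proposition 3.1 holds, and
$$|\psi^{(k)}(w)|\le\mathbb E\big|(\mathcal D+\mathfrak dW)^k\chi\big|.$$
Where $\chi$ is locally $1$, the expression on the right is a sum of products $d_{j_1}\cdots d_{j_m}$ with $j_1+\dots+j_m=k$, where $d_j=\mathcal D^{j-1}\mathfrak dW$. It remains to show that
$$d_j\prec N^{-j/1200}.\tag{3.8}$$

Let $\tau=TN^{-1/2}$. By (2.1), the field $b_e-W$ satisfies (3.5) in operator norm with an extra factor $N^{-1/2}$. By the product rule, each application of $\mathcal D$ therefore improves a family of bounds of the form (3.5) by a factor $\tau$.

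Thus $W_l=\mathcal D^lW$ satisfies (3.5) with an extra factor $\tau^l$. By (2.2), the scalar
$$K_l=\sigma^{-2}\langle W,W_l\rangle+\operatorname{tr}(DW\,DW_l)$$
satisfies it with an extra factor $T^2\tau^l$. By (2.2) and (3.6), $\mathfrak d(W_l)\prec T\tau^l$, and likewise $\mathfrak d(DW[W])\prec T\tau$.

Since $e$ is inactive, (3.7) gives $\mathcal D\,\mathfrak d(W_l)=\mathfrak d(W_{l+1})-K_l$. Hence
$$d_{j+1}=\mathfrak d(W_j)-\sum_{l<j}\mathcal D^{j-1-l}K_l.$$
For $j\ge2$ this is $\prec T^2\tau^{j-1}\le N^{-(j+1)/10}$. For $j=1$, (3.4) gives $d_2\prec N^{-1/600}$.

Finally, $Dd_1[W]=K_0+\mathfrak d(DW[W])\prec N^{-1/600}$. Integration by parts gives
$$\mathbb E\,d_1^{2q}=(2q-1)\,\mathbb E\big[d_1^{2q-2}\,Dd_1[W]\big].$$
By Hölder's inequality, $d_1\prec N^{-1/1200}$. This proves (3.8) and Proposition 3.1. ∎

## 4. Derivatives of invariant functions

For $k\in\{1,2,4\}$ let
$$V_k(A)=\nabla Y_k(A)=U_{k-1}(A)/r,\qquad X_k\Psi=D\Psi[V_k].$$
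The following statement is deterministic.

**Proposition 4.1.** Let $\Psi$ be smooth and invariant, let $H$ be regular, and put $M=\sum_{j=1}^5\|D^j\Psi(H)\|_{\rm HS}$. Write $\approx$ for equality up to $O(MN^{-1/100})$. At $H$ we have:

* **(a)** $|\partial_e^k\Psi|\le CMN^{-k/2+k\varepsilon_0}$ for $1\le k\le5$;
* **(b)** $N^{-1}\sum_{\rm off}\partial_e\Psi\approx0$ and $\sum_{\rm off}\partial_e^3\Psi\approx0$;
* **(c)** $r^{-1}\sum_{\rm off}\partial_e^2\Psi\approx X_2\Psi$;
* **(d)** $\sum_{\rm diag}\partial_e^2\Psi\approx X_1^2\Psi+\sqrt{2/\beta}\,X_2\Psi$;
* **(e)** $\sum_{\rm off}\partial_e^4\Psi\approx3X_2^2\Psi+3\sqrt{2/\beta}\,X_4\Psi$.

We may take $\Psi$ real. The sums are pairings of $D^k\Psi(H)$ with the tensors
$$\mathsf T_k=\sum_{\rm off}b_e^{\otimes k},\qquad\mathsf T_{\rm d}=\sum_{\rm diag}b_e^{\otimes2}.$$
All tensor norms in this section are Hilbert–Schmidt norms.

### Step 1. Projections onto invariant tensors

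Let $(P_\ell)$ be orthogonal projections summing to $I$. Assume either that all have rank $n=1$, or that all have ranks in $[n/2,2n]$ with $n\to\infty$. Let $\Pi$ project $\mathbb S^{\otimes k}$ onto the tensors fixed by all orthogonal or unitary matrices that commute with every $P_\ell$.

Regard a tensor $\mathsf T$ as an array with $k$ row and $k$ column indices. Choose a pairing $\pi$ of these indices, pairing rows with columns if $\beta=2$, and choose labels $\ell_1,\dots,\ell_k$. Contract the $m$-th pair against $P_{\ell_m}$, multiply by $N^{k/2}$, and call the result $\mathfrak c_{\pi,\ell}(\mathsf T)$. Then
$$\|\Pi\mathsf T\|^2\le Cn^{-k}\sum_{\pi,\ell}|\mathfrak c_{\pi,\ell}(\mathsf T)|^2.\tag{4.1}$$
Indeed, the labelled pairing arrays span the invariants, by the first fundamental theorem of invariant theory. For $n=1$ the distinct ones are orthonormal. For large $n$ their squared norms are of order $n^k$. After normalization, each has nonzero inner product with boundedly many others, and these products are $O(1/n)$. This proves (4.1).

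If $e$ sits at $(i,j)$, then $\mathfrak c_{\pi,\ell}(b_e^{\otimes k})$ is a linear combination of at most $2^k$ monomials
$$\prod_{m=1}^k(P_{\ell_m})_{p_mq_m},\qquad p_m,q_m\in\{i,j\}.\tag{4.2}$$
The coefficients are bounded, and depend only on $\pi$ and on the type of $b_e$. If $i\ne j$, each of $i,j$ occurs $k$ times. Call a factor with $p_m\ne q_m$ a *link*. For odd $k$, every such monomial has a link.

### Step 2. Exact symmetry

Let $\Pi_0$ correspond to the rank-one projections onto an eigenbasis of $H$. The associated group fixes $H$, so $\mathsf S=D^k\Psi(H)$ satisfies $\Pi_0\mathsf S=\mathsf S$.

Each factor in (4.2) is at most $N^{\varepsilon_0-1}$. So (4.1) gives $\|\Pi_0b_e^{\otimes k}\|\le CN^{-k/2+k\varepsilon_0}$. This proves (a), and also
$$\|\Pi_0\mathsf T_4\|+\|\Pi_0\mathsf T_{\rm d}\|\le CN^{4\varepsilon_0}.\tag{4.3}$$

For odd $k$, sum first over the label of one link, using Bessel's inequality
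$$\sum_\ell\Big|\sum_{i,j}(P_\ell)_{ij}a_{ij}\Big|^2\le\sum_{i,j}|a_{ij}|^2.$$
Here $a_{ij}$ is the product of the other $k-1$ factors, restricted to $i<j$. Summing over the remaining labels gives $\|\Pi_0\mathsf T_k\|^2\le CN^{k-1}N^2N^{2(k-1)(\varepsilon_0-1)}$. Thus
$$\|\Pi_0\mathsf T_1\|\le CN,\qquad\|\Pi_0\mathsf T_3\|\le CN^{2\varepsilon_0}.\tag{4.4}$$

### Step 3. Approximate symmetry

Divide the ordered eigenbasis into $R=\lceil N^{1/15}\rceil$ consecutive blocks of nearly equal sizes $n_\ell$, and put $n=N/R$. From now on $P_\ell$ and $\Pi$ refer to these blocks.

Each $P_\ell$ lies between the spectral projections of an open interval and of its closure. By regularity, the eigenvalues in a block span an interval of length $O(R^{-2/3})$, and
$$(P_\ell)_{ii}=n_\ell/N+O(N^{-1/3}).\tag{4.5}$$

We claim that, for $k\le4$,
$$\|\mathsf S-\Pi\mathsf S\|\le CMR^{-1/6}.\tag{4.6}$$
Consider the map $O\mapsto O\cdot\mathsf S=D^k\Psi(OHO^*)$ on $\prod_\ell SO(n_\ell)$ or $\prod_\ell SU(n_\ell)$. Its mean is $\Pi\mathsf S$, because $\Pi_0\mathsf S=\mathsf S$. Its distance from the mean and the norm of its gradient are constant.

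At the identity, its derivative in a direction $K$ is $D^{k+1}\Psi(H)[[K,H],\cdot\,]$. Since $K$ is block diagonal, $|[K,H]|\le C\sqrt NR^{-2/3}\|K\|_2$. So the squared norm of the gradient is at most $CNR^{-4/3}M^2$. The Poincaré inequality on these groups has constant $C/n$ in the metric $\|\cdot\|_2$ [M, Chapter 5]. This proves (4.6).

Next, sum a monomial (4.2) over $i<j$.

* With two or more links, the sum is at most $N$, by Cauchy–Schwarz.
* With one link, it pairs the strictly triangular all-ones matrix with a matrix of norm at most $1$. The triangular matrix has trace norm $O(N\log N)$, by dyadic decomposition into all-ones blocks. So the sum is $O(N\log N)$.
* With no link, the sum is $\binom N2\prod_m(n_{\ell_m}/N)+O(N^{5/3})$, by (4.5).

For odd $k$, (4.1) therefore gives
$$\|\Pi\mathsf T_k\|\le CR^kN^{1-k/2}\log N.\tag{4.7}$$

Let $\overline{\mathsf T}$ be the average of $\mathsf T$ over the full orthogonal or unitary group. Its contractions are obtained by replacing $P_\ell$ with $OP_\ell O^*$ and averaging over Haar-distributed $O$. Since $\mathbb E|(OP_\ell O^*)_{ii}-n_\ell/N|\le CN^{-1/2}$, the same three estimates hold for them. Hence $\mathfrak c_{\pi,\ell}(\mathsf T_4-\overline{\mathsf T}_4)=O(N^{5/3})$. In the same way $\mathfrak c_{\pi,\ell}(\mathsf T_{\rm d}-\overline{\mathsf T}_{\rm d})=O(N^{2/3})$. By (4.1),
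$$\|\Pi(\mathsf T_4-\overline{\mathsf T}_4)\|+\|\Pi(\mathsf T_{\rm d}-\overline{\mathsf T}_{\rm d})\|\le CR^4N^{-1/3}.\tag{4.8}$$

For any tensor $\mathsf T$,
$$\langle\mathsf S,\mathsf T\rangle=\langle\mathsf S-\Pi\mathsf S,\Pi_0\mathsf T\rangle+\langle\mathsf S,\Pi\mathsf T\rangle.$$
Now (4.4), (4.6) and (4.7) prove (b). By (4.3), (4.6) and (4.8), we may replace $\mathsf T_{\rm d}$ and $\mathsf T_4$ by their averages in (d) and (e).

### Step 4. The averaged tensors

For a uniform unit vector $u$,
$$\mathbb E(u^*Au)^2=\frac{(\operatorname{Tr}A)^2+\frac2\beta\operatorname{Tr}A^2}{N(N+2/\beta)}.$$
For off-diagonal $e$, the variable $\langle A,Ob_eO^*\rangle$ has the law of $\sqrt{\beta N}\operatorname{Re}(u'^*Au)$, with $u'$ a uniform unit vector in $u^\perp$. Given $u$, its fourth moment is
$$(3+O(1/N))\big(u^*A^2u-(u^*Au)^2\big)^2.$$
The mean of a product of $j$ quadratic forms in $u$ is a combination of products of traces, with coefficients $O(N^{-j})$. Therefore
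$$\langle\overline{\mathsf T}_{\rm d},A^{\otimes2}\rangle=\tfrac\beta2(\operatorname{Tr}A)^2+\operatorname{Tr}A^2+\cdots,\qquad\langle\overline{\mathsf T}_4,A^{\otimes4}\rangle=\tfrac{3\beta}2(\operatorname{Tr}A^2)^2+3\operatorname{Tr}A^4+\cdots.$$
The omitted terms are products of traces with coefficients $O(1/N)$. By (2.3) they have tensor norm $O(1/N)$.

Define equivariant fields and differential operators by
$$S_m=\sum_{e_1,\dots,e_m}b_{e_1}\cdots b_{e_m}\,\partial_{e_1}\cdots\partial_{e_m}\Psi,\qquad\mathcal P_m\Psi=\operatorname{Tr}S_m.$$
By (2.3), $|S_m|+\|DS_m\|_{\rm HS}\le CM$ for $m\le4$. We have shown
$$\sum_{\rm diag}\partial_e^2\Psi\approx\tfrac\beta2\mathcal P_1^2\Psi+\mathcal P_2\Psi,\qquad\sum_{\rm off}\partial_e^4\Psi\approx\tfrac{3\beta}2\mathcal P_2^2\Psi+3\mathcal P_4\Psi.\tag{4.9}$$

### Step 5. Reduction to first order

**Lemma 4.2.** If $S$ is smooth and equivariant and $H$ is regular, then at $H$,
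$$\operatorname{div}S=\langle H,S\rangle+O\big(N^{11/12}(|S|+\|DS\|_{\rm HS})\big).$$

*Proof.* Work in an eigenbasis, where $H=\operatorname{diag}(\lambda_a)$ and $S=\operatorname{diag}(s_a)$. Equivariance gives $DS[[K,H]]=[K,S]$ for skew-adjoint $K$. So for $e$ at $(a,b)$ with $\lambda_a\neq\lambda_b$,
$$\langle b_e,\partial_eS\rangle=\frac{s_a-s_b}{\lambda_a-\lambda_b}.$$

Let $\eta=N^{-1/6}$, $\omega_e=\eta^2/((\lambda_a-\lambda_b)^2+\eta^2)$ and $m_N(z)=N^{-1}\operatorname{Tr}(H-z)^{-1}$. By (2.4), $m_N(\lambda_a+\mathrm i\eta)$ is bounded, and its real part is $-\lambda_a/2+O(\sqrt\eta)$. In particular $\sum_e\omega_e^2\le CN^2\eta$, so
$$\Big|\sum_e\omega_e\langle b_e,\partial_eS\rangle\Big|\le CN\sqrt\eta\,\|DS\|_{\rm HS}.$$
The rest of the divergence is
$$\frac\beta2\sum_{a,b}\frac{(s_a-s_b)(\lambda_a-\lambda_b)}{(\lambda_a-\lambda_b)^2+\eta^2}=-\beta N\sum_as_a\operatorname{Re}m_N(\lambda_a+\mathrm i\eta)=\langle H,S\rangle+O(N\sqrt\eta\,|S|),$$
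since $\sum_a|s_a|\le C|S|$. ∎

Apply the lemma to the equivariant field $U_j(A)S_m(A)$. Its norm and that of its derivative are $O(M)$, by (2.2). With $U_{-1}=0$, the Chebyshev polynomials satisfy
$$\int\frac{U_j(x)-U_j(y)}{x-y}\,d\rho(y)=U_{j-1}(x).$$
By (2.1) and (2.4), it follows that $\sum_eb_e\,\partial_eU_j(H)=U_{j-1}(H)+O(N^{-1/3})$ in operator norm. Also $\sum_e(\partial_eS_m)b_e=S_{m+1}$. Dividing the conclusion of the lemma by $\beta N/2$ gives
$$\operatorname{Tr}(U_j(H)S_{m+1})\approx\operatorname{Tr}\big((HU_j(H)-U_{j-1}(H))S_m\big)=\operatorname{Tr}(U_{j+1}(H)S_m).$$
Iterating,
$$\mathcal P_m\Psi\approx\operatorname{Tr}(U_{m-1}(H)\nabla\Psi)=\sqrt{2/\beta}\,X_m\Psi\qquad(m=1,2,4).\tag{4.10}$$
For $m=1$ this is an exact identity of operators. Since $\mathcal P_2=\frac2{\beta N}\sum_e\partial_e^2$, the case $m=2$ and part (a) give (c).

Finally, apply the case $m=2$ to the invariant functions $\mathcal P_2\Psi$ and $X_2\Psi$. That case uses only their first two derivatives, which have norm $O(M)$. Since $\mathcal P_2X_2-X_2\mathcal P_2=\frac2r\mathcal P_2$, we obtain $\mathcal P_2^2\Psi\approx\frac2\beta X_2^2\Psi$. Now (4.9) gives (d) and (e), and Proposition 4.1 is proved. ∎

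## 5. Proof of Theorem 1

A computation with (2.1) gives
$$\langle A,V_k\rangle-\operatorname{div}V_k=kY_k+O\big(N^{-1}(1+Y_1^2+|Y_2|)\big).\tag{5.1}$$
For $k=1,2$ there is no error. For $k=4$ the left side equals, up to an additive constant,
$$\sqrt{\beta/2}\,\Big(\operatorname{Tr}(A^4-4A^2)-\tfrac1N(\operatorname{Tr}A)^2-\tfrac3N\big(\tfrac2\beta-1\big)\operatorname{Tr}A^2\Big).$$
The constant is determined by the fact that the left side has mean zero under $G$.

For $y=(y_1,y_2,y_4)$ define the equivariant map
$$\Gamma_y(A)=A+\sum_k(y_k-Y_k(A))V_k(A).$$
It approximately resets the three traces to the value $y$. For invariant $\Phi$ put $\bar\Phi(y)=\mathbb E\,\Phi(\Gamma_yG)$. This function does not depend on the entry laws.

**Proposition 5.1.** There is an absolute constant $c_0>0$ such that the following holds with $\Lambda=N^{c_0}$. Let $H$ be any Wigner matrix, whose laws may depend on $N$ but have uniformly bounded moments. Let $\Phi$ be smooth and invariant, with $|\Phi|\le1$ and $\|D^j\Phi\|_{\rm HS}\le C\Lambda^j$ for $j\le5$. Let $h:\mathbb R^3\to\mathbb R$ be $\Lambda$-Lipschitz, bounded by $\Lambda$, and supported in $|y|\le\Lambda$. Then
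$$\mathbb E[\Phi(H)h(Y(H))]=\mathbb E[\bar\Phi(Z)h(Z)]+O(N^{-c_0}).$$

*Proof.* For $|y|\le\Lambda$ and $\xi\in\mathbb R^3$, let
$$\Psi(A)=\Phi(\Gamma_yA)\,e^{\mathrm i\xi\cdot Y(A)}.$$
In this proof $\simeq$ means equality up to $O((\Lambda+|\xi|)^CN^{-1/100})$, with an absolute exponent $C$.

*Derivative bounds.* Consider a regular matrix. By (2.4), $|Y|\le CN^{2/3}$ and $\langle V_k,V_l\rangle=\mathbf 1_{k=l}+O(N^{-1/3})$. By (2.3), for $j\ge1$ and $|B|=1$,
$$\|D^jY_k\|_{\rm HS}\le C,\qquad\|D^j\langle B,V_k\rangle\|_{\rm HS}\le C/N.$$
So $D^j\Gamma_y:\mathbb S^{\otimes j}\to\mathbb S$ has bounded operator norm. The chain rule gives $\|D^j\Psi\|_{\rm HS}\le C(\Lambda+|\xi|)^j$ for $j\le5$. Moreover,
$$X_k\Gamma_y=V_k-\sum_l\langle V_k,V_l\rangle V_l+\sum_l(y_l-Y_l)DV_l[V_k].$$
Both this and $X_k^2\Gamma_y$ have norm $O(N^{-1/3})$, and $X_k^2Y_l=O(1/N)$. Therefore
$$X_k\Psi\simeq\mathrm i\xi_k\Psi,\qquad X_k^2\Psi\simeq-\xi_k^2\Psi.\tag{5.2}$$

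At an arbitrary matrix $A$, these derivatives are bounded by a power of $N+|\xi|+|A|$. By Lemma 2.1 we may therefore use Proposition 4.1 and (5.2) inside expectations, including at the intermediate points of one-coordinate Taylor expansions.

*The frequency $\xi_4$.* Take $\xi=(0,0,\xi_4)$. Gaussian integration by parts and (5.1) give $\mathbb E[Y_4\Psi(G)]\simeq\frac14\mathbb E[X_4\Psi(G)]$. Hence $\partial_{\xi_4}\mathbb E\Psi(G)\simeq-\frac{\xi_4}4\mathbb E\Psi(G)$, and
$$\mathbb E\Psi(G)\simeq\bar\Phi(y)\,e^{-\xi_4^2/8}.$$

Let $H_\theta=\sqrt\theta H+\sqrt{1-\theta}\,G$, with $G$ independent of $H$, and let $\kappa_3=\int x^3d\mu$. Use the cumulant expansion, with fifth-order remainders off the diagonal and third-order remainders on it. By Proposition 4.1(a), these sum to $O((\Lambda+|\xi|)^CN^{-1/2+5\varepsilon_0})$. We get
$$\frac d{d\theta}\mathbb E\Psi(H_\theta)\simeq\mathbb E\Big[\frac{v-1}2\sum_{\rm diag}\partial_e^2\Psi+\frac{\kappa_3\sqrt\theta}4\sum_{\rm off}\partial_e^3\Psi+\frac{\kappa\theta}{12}\sum_{\rm off}\partial_e^4\Psi\Big]\simeq\mathrm i\xi_4\frac{\kappa\theta}4\sqrt{\frac2\beta}\;\mathbb E\Psi(H_\theta).$$
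The second step uses (b), (d), (e) and (5.2). Integrating in $\theta$ gives $\mathbb E\Psi(H)\simeq\bar\Phi(y)\,\mathbb Ee^{\mathrm i\xi_4Z_4}$.

*The frequencies $\xi_1,\xi_2$.* Now let $\xi$ be arbitrary. We have the exact formulas
$$Y_1(H)=N^{-1/2}\sum_{\rm diag}x_e,\qquad Y_2(H)-\mathbb EZ_2=\frac1{2r}\sum_e(x_e^2-\mathbb Ex_e^2).$$
The cumulant expansion and (a) give $\mathbb E[Y_1\Psi]\simeq v\,\mathbb E[X_1\Psi]$.

For $x\sim\mu$, the identity
$$\mathbb E[(x^2-1)\psi(x)]=\kappa_3\,\mathbb E\psi'(x)+(1+\tfrac\kappa2)\,\mathbb E\psi''(x)$$
holds for quadratic $\psi$. In general it holds with a remainder controlled by $\psi'''$. By (a), these remainders and the diagonal terms are negligible in the formula for $Y_2$. Then (b) and (c) give
$$\mathbb E[(Y_2-\mathbb EZ_2)\Psi]\simeq\tfrac{2+\kappa}4\,\mathbb E[X_2\Psi].$$
By (5.2), for $k=1,2$,
$$\partial_{\xi_k}\mathbb E\Psi(H)\simeq(\mathrm i\,\mathbb EZ_k-\xi_k\operatorname{Var}Z_k)\,\mathbb E\Psi(H).$$
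These equations do not amplify errors when integrated away from $\xi_k=0$. So for all $\xi$,
$$\mathbb E\big[\Phi(\Gamma_yH)e^{\mathrm i\xi\cdot Y(H)}\big]\simeq\bar\Phi(y)\,\mathbb Ee^{\mathrm i\xi\cdot Z}.$$

*Inversion.* Let $\gamma_\eta$ be the centered Gaussian density on $\mathbb R^3$ with covariance $\eta^2I$. Fourier inversion gives
$$\mathbb E[\Phi(\Gamma_yH)\,\gamma_\eta(y-Y(H))]=\bar\Phi(y)\,\mathbb E\gamma_\eta(y-Z)+O\big((\Lambda/\eta)^CN^{-1/100}\big).$$
Multiply by $h(y)$ and integrate. We have $|\Gamma_yH-H|\le|y-Y(H)|\sum_k|V_k(H)|$, and $\bar\Phi$ is $C\Lambda$-Lipschitz. So the two integrals differ from $\mathbb E[\Phi(H)h(Y(H))]$ and $\mathbb E[\bar\Phi(Z)h(Z)]$ by $O(\eta\Lambda^2)$. Take $\eta=\Lambda^{-3}$ and $c_0$ small. ∎

*Proof of Theorem 1.* A Doeblin law has infinite support, so its Hankel moment matrices are positive definite. Any fixed one remains positive definite after formally deconvolving a Gaussian of small enough variance. The deconvolved moments are then those of a finitely supported law.

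Thus $\mu$ and $\nu$ agree, to any fixed order, with laws having a Gaussian component of fixed size. Those laws are Doeblin. By Theorem 3, we may assume that $H$ has such a component.

Let $t=N^{-c_0}$. Then $H$ has the law of $\sqrt{1-t}\,H'+\sqrt t\,G$, for an independent Wigner matrix $H'$ with uniformly bounded moments. The parameters of $H'$ differ from $(v,\kappa)$ by $O(t)$. Since $v>0$ and $\kappa>-2$, its density $p'$ satisfies $\int|p'-p|=O(t)$.

Let $F$ be measurable and invariant with $|F|\le1$, and put
$$\Phi(A)=\mathbb EF(\sqrt{1-t}\,A+\sqrt t\,G).$$
The derivatives of $\Phi$ are rescaled Hermite coefficients of a bounded function. Bessel's inequality gives $\|D^j\Phi\|_{\rm HS}\le\sqrt{j!}\,t^{-j/2}$.

Let $\varrho=\sqrt{a\log N}$. Let $\chi$ be a $1$-Lipschitz cutoff equal to $1$ for $|y|\le\varrho$ and $0$ for $|y|\ge\varrho+1$. Choose $a$ so small that $h=\chi L$ is bounded by $t^{-1/4}$ and is $t^{-1/4}$-Lipschitz. Proposition 5.1 with $\Phi=1$ shows that $|Y|\le\varrho$ with probability $1-O(N^{-c})$, for both $H$ and $H'$.

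Apply Proposition 5.1 first to $H'$ and then to $G$. Up to errors $O(N^{-c})$,
$$\mathbb EF(H)=\mathbb E[\Phi(H')\chi(Y(H'))]=\int\bar\Phi\,\chi\,p=\int\bar\Phi\,h\,p_0=\mathbb E[\Phi(G)h(Y(G))].$$
By reversibility the last term equals $\mathbb E[F(G)h(Y(G_t))]$, where $G_t=\sqrt{1-t}\,G+\sqrt t\,G'$ and $G'$ is an independent copy of $G$. The Hermite expansion gives
$$\mathbb E|Y(G_t)-Y(G)|^2\le Ct\sum_k\mathbb E|V_k|^2\le Ct.$$
So replacing $G_t$ by $G$ costs $O(t^{1/4})$. Taking $F=\mathbf 1_{\lambda\in\mathcal E}\mathbf 1_{|Y|\le\varrho}$ proves the main estimate.

By Proposition 5.1, the laws of $Y(H)$ and $Y(G)$ converge to $p$ and $p_0$. The function $L$ is positive and continuous. This gives mutual contiguity and the limit of the total variation distance. ∎

## 6. The coupling and the applications

*Proof of Theorem 2.* Let $z=(z_1,z_2,z_4)$ lie in a fixed compact set. Put $V=\sum_kz_kV_k$ and $\Xi_z(A)=A+V(A)$. On $\Omega=\{\|A\|<3\}$ this map applies an increasing polynomial to $A$. It is injective there, and its image contains $\{\|A\|<5/2\}$. By change of variables, for bounded $\Theta$,
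$$\mathbb E[\mathbf 1_\Omega\,\Theta(\Xi_zG)\,\mathcal J]=\mathbb E\Theta(G)+o(1),\qquad\mathcal J=e^{-\langle G,V\rangle-|V|^2/2}\det(I+DV).\tag{6.1}$$

On $\Omega$ we have $\|DV\|=O(1/N)$, so
$$\log\det(I+DV)=\operatorname{div}V-\tfrac12\operatorname{tr}[(DV)^2]+O(1/N).$$
The eigenvalues of $r\,DV$ are the divided differences of $\sum_kz_kU_{k-1}$ at pairs of eigenvalues of $G$. The $U_j$ are orthonormal in $L^2(\rho)$, and
$$\frac{U_{k-1}(x)-U_{k-1}(x')}{x-x'}=\sum_{j=0}^{k-2}U_j(x)U_{k-2-j}(x').$$
Hence $|V|^2\to\sum_kz_k^2$ and $\operatorname{tr}[(DV)^2]\to\sum_k(k-1)z_k^2$ in probability. Since $p_0(y)\propto\exp(-\sum_kky_k^2/2)$, formula (5.1) gives
$$\mathcal J=(1+o_{\mathbb P}(1))\,\frac{p_0(Y(G)+z)}{p_0(Y(G))}.$$
Also $Y(\Xi_zG)=Y(G)+z+o_{\mathbb P}(1)$. On $\Omega$, the difference $Y(\Xi_zG)-Y(G)$ is bounded, and $\mathcal J$ is bounded wherever $Y(G)$ is.

Let $0\le F\le1$ be invariant, and let $h$ be continuous with compact support. Take $\Theta=F\,h(Y)\,p_0(Y-z)/p_0(Y)$ in (6.1). Uniformly in $F$ and $z$,
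$$\mathbb E[F(\Xi_zG)\,h(Y(G)+z)]=\mathbb E\Big[F(G)\,h(Y(G))\,\frac{p_0(Y(G)-z)}{p_0(Y(G))}\Big]+o(1).$$

Set $z_4=\mathbb EZ_4$. Let $h(y)$ be the density of $(Z_1,Z_2)$ at $(y_1,y_2)$, multiplied by a cutoff $0\le\chi(y)\le1$. Integrate over $(z_1,z_2)\in[-K,K]^2$. The left side is at most $\mathbb EF(Q(G))$. As $K\to\infty$, the main term on the right tends to $\mathbb E[F(G)(\chi L)(Y(G))]$, uniformly in $F$ and $N$.

Let $\chi$ increase to $1$ and use Theorem 1. We get $\mathbb EF(Q(G))\ge\mathbb EF(H)-o(1)$, uniformly in $F$. The same holds for $1-F$, so $d_{\rm TV}(\lambda(Q(G)),\lambda(H))\to0$. With probability $1-o(1)$, $Q$ is increasing on the spectrum of $G$. A maximal coupling completes the proof. ∎

*Proof of Corollary 4.* In the coupling of Theorem 2, $Q(x)-x$ and $Q'(x)-1$ are $O_{\mathbb P}(1/N)$, uniformly on $[-3,3]$.

(1) All gaps of $H$ equal the corresponding gaps of $G$ up to a factor $1+O_{\mathbb P}(1/N)$. For the GOE, the stated limit is the theorem of Feng, Tian and Wei [FTW], in our normalization.

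(2) For $E=Q(E')$ with $|E'|\le2$, we have, uniformly in $E'$,
$$\log\frac{|\det(E-H)|}{|\det(E'-G)|}=\sum_i\log\frac{Q(E')-Q(\lambda_i(G))}{E'-\lambda_i(G)}=O_{\mathbb P}(1),\qquad N(E^2-E'^2)=O_{\mathbb P}(1).$$
For $G$ the assertion is proved in [AZ]. Apply it with slightly larger and slightly smaller values of $\eta$.

(3) The GUE kernel satisfies $\operatorname{Var}\operatorname{Tr}\varphi(G)=\frac12\iint(\varphi(x)-\varphi(y))^2K_N(x,y)^2\,dx\,dy$. By the Christoffel–Darboux formula,
$$K_N(x,y)^2\le\frac{w_N(x)w_N(y)}{(x-y)^2},$$
where $w_N$ is the sum of the squares of two consecutive normalized Hermite functions. It has integral $2$ and is uniformly bounded on compact subsets of $(-2,2)$. So the variance is at most $C\|\varphi\|_{H^{1/2}}^2$ for $\varphi$ supported in a fixed such subset.

Write $\varphi=\sum_ka_kC_k$ on $[-2,2]$, and let $Z_k^0\sim\mathcal N(0,1/k)$ be independent. Johansson's theorem [J] for smooth functions, together with approximation in $H^{1/2}$, gives
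$$\big(\operatorname{Tr}\varphi(G)-\mathbb E\operatorname{Tr}\varphi(G),\ Y(G)\big)\Rightarrow\Big(\sum_{k\ge1}ka_kZ_k^0,\ Z_1^0,Z_2^0,Z_4^0\Big).$$
By Theorem 1, the limit for $H$ is this law reweighted by $L(Z_1^0,Z_2^0,Z_4^0)$. The reweighting replaces these three variables by $Z_1,Z_2,Z_4$, so the limit is Gaussian. ∎
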